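# The sharp growth gap for lower semicontinuity of quasiconvex integrals of differential forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sil proved that $\int f(d\omega_1,\dots,d\omega_m)$ is weakly lower semicontinuous in $W^{d,\mathbf p}$ when $f$ is vectorially ext. quasiconvex and has growth $p_i$ in its $i$-th argument. We allow any growth $q_i\le np_i/(n-1)$, including equality apart from one exceptional case, and we remove his extra hypothesis for $p_i=1$. The case of equality is new even for gradients. We also show that lower semicontinuity can fail for every $n\ge2$, every $p\ge1$ and every $q>np/(n-1)$.

## 1. Introduction

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be bounded and open, and let $\Lambda^{\mathbf k}=\prod_{i=1}^m\Lambda^{k_i}(\mathbb R^n)$ with $1\le k_i\le n$. A continuous $f:\Lambda^{\mathbf k}\to\mathbb R$ is *vectorially ext. quasiconvex*, here simply *quasiconvex*, if
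$$\int_{\mathbb R^n}\big(f(\xi+d\phi)-f(\xi)\big)\,dx\ge0\qquad\text{for all }\xi\in\Lambda^{\mathbf k},\ \phi\in C_c^\infty(\mathbb R^n;\Lambda^{\mathbf k-1}).$$
When all $k_i=1$, this is Morrey's quasiconvexity on $\mathbb R^{m\times n}$.

### 1.1. Previous results

**Differential forms.** Sil [S, §4.2] considers quasiconvex $f$ with
$$-C\Big(1+\sum_i|\xi_i|^{s_i}\Big)\le f(\xi)\le C\Big(1+\sum_i|\xi_i|^{p_i}\Big),$$
where $s_i<p_i$ or $s_i=p_i=1$. If $p_i=\infty$, the powers of $|\xi_i|$ are replaced by any continuous increasing function. On smooth domains he proves lower semicontinuity along sequences $\omega_i^j\rightharpoonup\omega_i$ in $W^{d,p_i}=\{\omega\in L^{p_i}:d\omega\in L^{p_i}\}$, under the following extra hypothesis.

> **(H)** If $p_i=1<k_i$, then either $\omega_i^j\to\omega_i$ strongly in $L^1$, or $\omega_i^j-\omega_i$ has zero tangential trace.

In [S, §4.3] he extends this to Carathéodory integrands $f(x,\xi)$. There the constant terms may be $L^1$ functions, and the coefficient of $|\xi_i|^{p_i}$, for $1<p_i<\infty$, may be a measurable function.

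Fonseca, Leoni and Müller [FLM] allow growth $q$ above the integrability exponent $p$ for constant-rank constraints, which include $d\xi=0$. They treat a single pair of exponents with $q<\min\{np/(n-1),p+1\}$.

**Gradients.** Suppose $0\le f\le C(1+|\xi|^q)$, $u_j\in W^{1,q}$ and $u_j\rightharpoonup u$ in $W^{1,p}$. The best results I know are these.

- Lower semicontinuity holds for $q<np/(n-1)$. This is due to Fonseca and Malý [FMa]; see also [BFM]. Kristensen [K2] proved it for $p=1$ with limits in $BV$. Gmeineder and Kristensen [GK] treat signed integrands in the same open range.
- At $q=np/(n-1)$, Kristensen [K1] proved it for $p>1$ under the stronger assumption $f(\xi)=o(|\xi|^q)$. For polyconvex integrands, the borderline case $(p,q)=(n-1,n)$ is treated in [DS, CD]. At this exponent the relaxed energy need not be subadditive as a set function [AD].
- Soneji [So] treats $p=1$ and $q<2$ under additional integrability bounds on $u_j$ and regularity assumptions on $u$.
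- Malý [M] gave a counterexample with $q=n$ and $p<n-1$. It shows optimality at the single point $(n-1,n)$ of the line $q=np/(n-1)$. I know of no earlier autonomous counterexample with $p\ge n-1$.

### 1.2. New results

Call $(k,p,q)$ *admissible* if either $p=q=\infty$, or
$$1\le p\le q\le\frac{np}{n-1}<\infty\quad\text{and}\quad(k,p,q)\ne\Big(n-1,\,1,\,\frac n{n-1}\Big).$$

**Theorem A.** *Let $(k_i,p_i,q_i)$ be admissible for $1\le i\le m$, and put $I=\{i:p_i<\infty\}$. Let $f:\Omega\times\Lambda^{\mathbf k}\to[0,\infty)$ be a Carathéodory function such that the following hold for almost every $x_0$.*

1. *The function $f(x_0,\cdot)$ is quasiconvex. For each $R$ there is $C$ such that $f(x_0,\xi)\le C(1+\sum_{i\in I}|\xi_i|^{q_i})$ whenever $|\xi_i|\le R$ for all $i\notin I$.*
2. *For each $\varepsilon>0$ there is a neighbourhood of $x_0$ in which, for all $\xi$,*
$$f(x_0,\xi)\le(1+\varepsilon)f(x,\xi)+\varepsilon\Big(1+\sum_{i\in I}|\xi_i|^{p_i}\Big).$$

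*Let $\xi_i^j\in L^{q_i}_{\rm loc}(\Omega;\Lambda^{k_i})$ be closed forms that are bounded in $L^{p_i}(\Omega)$ and converge to $\xi_i$ in distributions. Then*
$$\liminf_{j\to\infty}\int_\Omega f(x,\xi^j)\,dx\ge\int_\Omega f(x,\xi^{\rm ac})\,dx .$$
*If $p_i=1$, the limit $\xi_i$ may be a measure; $\xi^{\rm ac}$ denotes the density of the absolutely continuous part of $\xi$.*

For autonomous $f$, condition 2 is automatic. In that case $f\ge0$ can be replaced by equi-integrability of the negative parts $f^-(\xi^j)$: apply the theorem to $\max\{f,-L\}+L$ and let $L\to\infty$. Sil's lower bound gives this equi-integrability, using the Dunford–Pettis theorem when $p_i=1$.

Thus the case $\mathbf q=\mathbf p$ already contains Sil's autonomous theorem, without (H). Remark 2.5 removes (H) from his Carathéodory theorem as well.

**Theorem B.** *Let $n\ge2$, $1\le p<\infty$ and $np/(n-1)<q<\infty$, and put $Q=(0,1)^n$. There exist $m$, a quasiconvex $f:\mathbb R^{m\times n}\to\mathbb R$ with*
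$$c|\xi|^p\le f(\xi)\le C(1+|\xi|^q),\qquad c>0,$$
*and maps $u_j\in C^\infty(\overline Q;\mathbb R^m)$ such that*
$$u_j\rightharpoonup0\ \text{ in }W^{1,p}(Q),\qquad\limsup_{j\to\infty}\int_Qf(\nabla u_j)\,dx<f(0).$$

The two theorems together determine the classical threshold.

**Corollary C.** *Let $1\le p\le q<\infty$ and $(n,p,q)\ne(2,1,2)$. The following are equivalent.*

- *For every $m$, every bounded open $\Omega$ and every quasiconvex $f$ on $\mathbb R^{m\times n}$ with $0\le f\le C(1+|\xi|^q)$, the integral $\int_\Omega f(\nabla u)$ is lower semicontinuous along $W^{1,q}$ maps converging weakly in $W^{1,p}$.*
- $q\le np/(n-1)$.

**The excluded triple cannot be admitted in Theorem A when $n\ge3$.** Take
$$\mathbf k=(1,n-1),\quad\mathbf p=(n-1,1),\quad\mathbf q=\Big(n,\frac n{n-1}\Big),\quad f=|\xi_1\wedge\xi_2|.$$
Points have zero $W^{1,n-1}$-capacity in $\mathbb R^{n-1}$. So there are smooth $\theta_j(x')\to0$ in $W^{1,n-1}((0,1)^{n-1})$ that equal $1$ near $j^{-1}\mathbb Z^{n-1}$. Choose smooth $\rho_j(x')\ge0$, supported in $\{\theta_j=1\}$, bounded in $L^1$ and tending to $1$ in distributions. The closed forms
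$$\xi_1^j=d\big((1-\theta_j)x_n\big),\qquad\xi_2^j=\rho_j\,dx_1\wedge\dots\wedge dx_{n-1}$$
satisfy $f(\xi^j)=0$ on $Q$, whereas $f=1$ at their limit.

I do not decide the case $(n,p,q)=(2,1,2)$. In Theorem B the number $m$ depends on $n,p,q$, and optimality is not claimed for each fixed $m$ and $\mathbf k$.

### 1.3. Methods and notation

Theorem A uses the blow-up method of [FMü] and, as in [FMa, K1], an extension from a sphere that gains integrability. At the endpoint this extension is not compact. The new step is to deform the sphere, using the Lovász local lemma, so that all its small patches carry little energy simultaneously.

Theorem B borrows from [M] the idea of thin tubes leading to the boundary. The determinant used there is replaced by new integrands that vanish near the origin and behave almost like null Lagrangians on one rigid bump function.

We write $B_r$ for the ball of radius $r$ centred at $0$, $\langle g\rangle_B$ for the average of $g$ over $B$, and $M$ for the uncentred maximal operator.

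## 2. Proof of Theorem A

### 2.1. Potentials and extensions

**Lemma 2.1.** *There is a linear operator $T$, preserving smoothness, such that $dT\zeta=\zeta$ on $B_2$ for every closed $k$-form $\zeta\in L^1_{\rm loc}(B_3)$. If $\zeta^j\to0$ in $\mathcal D'(B_3)$ and $\zeta^j$ is bounded in $L^p(B_2)$, $1\le p\le\infty$, then $T\zeta^j\to0$ in $L^p(B_2)$.*

*Proof.* Following [IL], average Poincaré's homotopy operator over its base point, with a weight $\rho\in C_c^\infty(B_1)$ of integral one. This gives $dT\zeta=\zeta$, preserves smoothness, and yields
$$T\zeta(x)=\int\Big[\int_1^\infty(t-1)^{k-1}t^{n-k}\rho(x+t(y-x))\,dt\Big]\,(x-y)\lrcorner\,\zeta(y)\,dy.$$
For $x\in\overline B_2$, the kernel is supported in $y\in\overline B_2$, is smooth off the diagonal, and is bounded by $C|x-y|^{1-n}$. Split it smoothly at $|x-y|\approx\varepsilon$. The near part has norm at most $C\varepsilon$ on $L^p(B_2)$. The far part, applied to $\zeta^j$, tends to zero uniformly. ∎

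**Lemma 2.2.** *Let $(k,p,q)$ be admissible and let $\alpha$ be a smooth $(k-1)$-form on $\mathbb R^{n-1}$ supported in the unit ball. There is a smooth $(k-1)$-form $\widetilde\alpha$ on $\mathbb R^{n-1}\times\mathbb R$, supported in $\{|x|\le2,\ |t|\le1\}$, whose pullback to $\{t=0\}$ is $\alpha$ and which satisfies*
$$\|d\widetilde\alpha\|_{L^q(\{t>0\})}\le C\big(\|d\alpha\|_p+\|\alpha\|_p\big).$$

*Proof.* Let $\rho$ be a mollifier supported in the unit ball of $\mathbb R^{n-1}$. Put $\Phi_h(x,t)=x-th$ and
$$\widetilde\alpha=\chi(t)\int\Phi_h^*\alpha\;\rho(h)\,dh,$$
where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. The term of $d\widetilde\alpha$ containing $\chi'$ is bounded pointwise by $C\|\alpha\|_1$.

Write $\beta=d\alpha$. For $t>0$, the coefficients of the other term are $\chi(t)$ times linear combinations of functions $\kappa_t*\beta_J$. Here $\kappa$ is $\rho$ or $h_l\rho$, and $\kappa_t=t^{1-n}\kappa(\cdot/t)$. The case $p=q=\infty$ follows at once. Otherwise it suffices to prove
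$$\int_0^1\|\kappa_t*\beta_J\|_q^q\,dt\le C\qquad\text{when }\|\beta\|_p=1.\tag{2.1}$$
We may assume $k\le n-1$, since $\beta=0$ for $k=n$.

*Case $q<np/(n-1)$.* Young's inequality bounds the integrand by $Ct^{-(n-1)(q/p-1)}$, which is integrable.

*Case $q=np/(n-1)$ and $p>1$.* We have $|\kappa_t*\beta_J|\le C\min\{M\beta,t^{-(n-1)/p}\}$. Hence
$$\int_0^\infty|\kappa_t*\beta_J(x)|^q\,dt\le C\,M\beta(x)^{q-p/(n-1)}=C\,M\beta(x)^p,$$
and the maximal theorem gives (2.1).

*Case $p=1$ and $q=n/(n-1)$.* By admissibility, $k\le n-2$. Now (2.1) is an estimate of Bourgain–Brezis type [BB], and we prove it by Van Schaftingen's slicing argument [VS].

Choose $l\in\{1,\dots,n-1\}\setminus J$. The $J\cup\{l\}$ component of $d\beta=0$ says that $\beta_J=X_l$ for a compactly supported divergence-free field $X$ with $|X|\le|\beta|$. By duality we must show, for $G\in C_c^\infty(\mathbb R^{n-1}\times(0,1))$, that
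$$\Big|\int X_l\,\varphi\Big|\le C\|G\|_n,\qquad\text{where }\varphi=\int_0^\infty\varphi_t\,dt,\quad\varphi_t=\kappa_t(-\,\cdot)*G(\cdot,t).$$
Define
$$\gamma(s,t)^n=\frac1t\int_{|x_l-s|<t}|G(x,t)|^n\,dx,\qquad\Gamma(s)^n=\int_0^\infty\gamma(s,t)^n\,dt,\qquad b(s)=\int_{x_l=s}|X|.$$
Then $\int\Gamma^n=2\|G\|_n^n$ and $\int b\le1$. On $\{x_l=s\}$, Hölder's inequality gives
$$|\varphi_t|+t|\nabla\varphi_t|\le Ct^{(2-n)/n}\gamma(s,t).$$
Split $\varphi=\varphi'+\varphi''$ into the integrals over $t<\lambda$ and $t>\lambda$. By Hölder's inequality in $t$, on this hyperplane
$$|\varphi'|\le C\Gamma(s)\lambda^{1/n},\qquad|\nabla\varphi''|\le C\Gamma(s)\lambda^{1/n-1}.$$
Extend $\varphi''|_{x_l=s}$ to a function $\psi$ independent of $x_l$. The divergence theorem gives $\int_{x_l=s}X_l\varphi''=\int_{x_l<s}X\cdot\nabla\psi$. Therefore
$$\Big|\int_{x_l=s}X_l\varphi\Big|\le C\Gamma(s)\big(b(s)\lambda^{1/n}+\lambda^{1/n-1}\big).$$
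Slices with $b(s)=0$ contribute nothing. On the others, $\lambda=1/b(s)$ gives the bound $C\Gamma(s)b(s)^{1-1/n}$. Integrating in $s$ and using Hölder's inequality finishes the proof. ∎

### 2.2. A sphere with no bad patch

Let $\mathbb S=\partial B_1$ and let $\delta>0$ be small. Fix $0\le\varphi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. For $a\in\mathbb Z^n$ put
$$\varphi_a(x)=\varphi(x/\delta-a),\qquad S_a=\mathbb S\cap\operatorname{supp}\varphi_a.$$
The set $\mathcal A=\{a:S_a\ne\emptyset\}$ has at most $C\delta^{1-n}$ elements, and $\mathcal H^{n-1}(S_a)\le C\delta^{n-1}$.

**Lemma 2.3.** *Let $g\ge0$ be continuous on $B_2$, with $\int_{B(x,\delta)}g\le A\delta^n$ for all $x\in\mathbb S$. There is a smooth diffeomorphism $\Psi$ of $\mathbb R^n$ with $|\Psi(x)-x|\le\delta$ and $|\nabla\Psi-\mathrm{Id}|\le\frac12$ such that*
$$\int_{S_a}g\circ\Psi\,d\mathcal H^{n-1}\le C(n)A\delta^{n-1}\qquad\text{for every }a\in\mathcal A.$$

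*Proof.* Let $Y_a$, $a\in\mathcal A$, be independent and uniformly distributed in $B_c$, and set
$$\Psi(x)=x+\delta\sum_a\varphi_a(x)Y_a.$$
For small $c=c(n)$ the two pointwise bounds hold, so $\Psi$ is a diffeomorphism.

For $x\in\mathbb S$, some $\varphi_a(x)$ is at least $2^{-n}$. Conditioning on the other variables shows that $\Psi(x)$ has density at most $C\delta^{-n}$, supported in $\overline B(x,\delta)$. Thus $\mathbb E\,g(\Psi(x))\le CA$. By Markov's inequality, the event
$$\int_{S_a}g\circ\Psi\,d\mathcal H^{n-1}>LA\delta^{n-1}$$
has probability at most $C/L$. It depends only on the $Y_b$ with $|b-a|_\infty\le1$, so it is mutually independent of all but at most $5^n$ of the other events.

The Lovász local lemma [AS, Ch. 5] states the following. If each of finitely many events has probability at most $P$, each is mutually independent of all but at most $D$ others, and $eP(D+1)\le1$, then with positive probability none occurs. It applies once $L=L(n)$ is large. ∎

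**Proposition 2.4.** *Let $\zeta^j$ be smooth closed $\Lambda^{\mathbf k}$-valued forms on $B_3$ that tend to $0$ in distributions. Suppose $|\zeta_i^j|\le A$ for $i\notin I$, and*
$$\limsup_j\int_F\sum_{i\in I}|\zeta_i^j|^{p_i}\le A|F|\qquad\text{for all compact }F\subset B_3.$$
*For small $\delta$ and $j\ge j(\delta)$, there are an open set $U$ with $B_{1-\delta}\subset U\subset B_{1+\delta}$ and a form $\phi$ supported in $B_{1+C\delta}$, with $\phi$ and $d\phi$ bounded, such that*
$$d\phi=\zeta^j\ \text{ on }U,\qquad\|d\phi_i\|_{L^{q_i}(\mathbb R^n\setminus U)}\le C\delta^{1/q_i}\quad(1\le i\le m).$$
*The constant $C$ is independent of $\delta$ and $j$.*

*Proof.* Put $\omega^j=T\zeta^j$ and $g_i=|\zeta_i^j|+\delta^{-1}|\omega_i^j|$. Use Lemma 2.1 and a finite cover of $\mathbb S$ by balls of radius $\delta$. For large $j$ we obtain $g_i\le C$ on $B_2$ for $i\notin I$, and
$$\sup_{x\in\mathbb S}\int_{B(x,\delta)}\sum_{i\in I}g_i^{p_i}\le C\delta^n.$$
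Choose $\Psi$ by Lemma 2.3 for $g=\sum_{i\in I}g_i^{p_i}$.

Fix $i$, and let $\alpha_a$ be the pullback of $\varphi_a\Psi^*\omega_i^j$ to $\mathbb S$. Then
$$\|d\alpha_a\|_{L^{p_i}(\mathbb S)}+\delta^{-1}\|\alpha_a\|_{L^{p_i}(\mathbb S)}\le C\|g_i\circ\Psi\|_{L^{p_i}(S_a)}\le C\delta^{(n-1)/p_i}.$$
Apply Lemma 2.2 in polar coordinates near $S_a$, rescaled by a fixed multiple of $\delta$. This gives a smooth extension $\widetilde\alpha_a$, supported in $B(\delta a,C\delta)$, with
$$\|d\widetilde\alpha_a\|_{L^{q_i}(\mathbb R^n\setminus B_1)}\le C\delta^{n/q_i-(n-1)/p_i}\,\delta^{(n-1)/p_i}=C\delta^{n/q_i}.$$

Define $\eta_i=\Psi^*\omega_i^j$ in $B_1$ and $\eta_i=\sum_a\widetilde\alpha_a$ outside $B_1$. The tangential traces agree, so $d\eta_i$ has no singular part on $\mathbb S$. There are at most $C\delta^{1-n}$ supports and they have bounded overlap. Hence
$$\|d\eta_i\|_{L^{q_i}(\mathbb R^n\setminus B_1)}\le C\delta^{1/q_i}.$$
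Take $\phi=(\Psi^{-1})^*\eta$ and $U=\Psi(B_1)$. ∎

### 2.3. Blow-up

We may assume that the lower limit in Theorem A is a finite limit. Passing to a subsequence,
$$f(x,\xi^j)\,dx\overset*\rightharpoonup\mu,\qquad\Big(1+\sum_{i\in I}|\xi_i^j|^{p_i}\Big)dx\overset*\rightharpoonup\lambda.$$
Since $\mu\ge0$ and $\mu(\Omega)\le\lim_j\int_\Omega f(x,\xi^j)$, it suffices to prove $\mu^{\rm ac}\ge f(\cdot,\xi^{\rm ac})$ almost everywhere.

Almost every $x_0$ satisfies conditions 1 and 2, together with
$$r^{-n}\big|\nu-\nu^{\rm ac}(x_0)\,dx\big|(B(x_0,r))\to0\quad\text{as }r\to0,\qquad\text{for }\nu=\mu,\lambda,\xi.$$
Fix such a point, and write $f_0=f(x_0,\cdot)$ and $\xi_0=\xi^{\rm ac}(x_0)$. A diagonal choice of $r_l\to0$ and $j_l\to\infty$ gives closed forms $\theta^l(x)=\xi^{j_l}(x_0+r_lx)$ such that, tested against $C_c(B_4)$,
$$\theta^l\to\xi_0,\qquad f(x_0+r_lx,\theta^l)\to\mu^{\rm ac}(x_0),\qquad1+\sum_{i\in I}|\theta_i^l|^{p_i}\to\lambda^{\rm ac}(x_0).$$
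Condition 2 then yields
$$\limsup_l\int_{B_{1+\delta}}f_0(\theta^l)\le\mu^{\rm ac}(x_0)|B_{1+\delta}|\qquad(0<\delta<1).\tag{2.2}$$

Each $\theta_i^l$ lies in $L^{q_i}(B_4)$. By condition 1 and Vitali's convergence theorem, a sufficiently fine mollification changes $\theta^l$, $f_0(\theta^l)$ and $|\theta_i^l|^{p_i}$, $i\in I$, by at most $1/l$ in $L^1(B_3)$. It preserves closedness and the $L^\infty$ bounds. So we may assume that $\theta^l$ is smooth on $B_3$.

Apply Proposition 2.4 to $\theta^l-\xi_0$. The resulting $\phi$ is allowed in the quasiconvexity inequality, by mollification and bounded convergence. Using $f_0\ge0$ and condition 1,
$$|B_1|f_0(\xi_0)\le\int_{B_{1+C\delta}}f_0(\xi_0+d\phi)\le\int_{B_{1+\delta}}f_0(\theta^l)+C\delta.$$
Let $l\to\infty$, use (2.2), and then let $\delta\to0$. This gives $f_0(\xi_0)\le\mu^{\rm ac}(x_0)$ and proves Theorem A. ∎

**Remark 2.5.** Hypothesis (H) is also unnecessary in Sil's Carathéodory theorem. Let $B$ be a ball with $2B\subset\Omega$. For each $i$ with $p_i=1$, replace $\omega_i^j$ on $B$ by $Td\omega_i^j$, with $T$ rescaled to $B$. By Lemma 2.1 the new potentials converge strongly in $L^1(B)$, so Sil's theorem applies on $B$. Now exhaust $\Omega$ in measure by finite disjoint unions of such balls. The remainder is controlled because the negative parts of $f(x,d\omega^j)$ are equi-integrable.

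## 3. A rigid bump function

From now on we work with gradients. The next proposition is the main tool for Theorem B.

**Proposition 3.1.** *Let $m_0=n^2+n+2$. There exist $R,\tau>0$ and $V\in C_c^\infty(B_R;\mathbb R^{m_0})$ with the following property. Let $1<s<2$ and $0<\eta<1$, and let $\psi\in C_c^\infty(B_1)$ satisfy $\int\psi=0$ and $\operatorname{Lip}\psi\le1$. Then there is $g:\mathbb R^{m_0\times n}\to\mathbb R$ such that:*

- (a) *$g=0$ on $\{|\xi|\le\tau\}$, and $\operatorname{Lip}g\le C\eta^{1-s}$;*
- (b) *$\int g(\nabla\phi)\ge0$ for every compactly supported Lipschitz map $\phi$;*
- (c) *$\|g(\nabla V)-\psi\|_1\le C\eta$.*

*The constant $C$ depends only on $n$ and $s$.*

### 3.1. Construction of $V$

Write $\phi=(\phi_1,\phi_2,\phi_3,\phi_4)$, with values in $\mathbb R\times\mathbb R\times\mathbb R^n\times\mathbb R^{n\times n}$. Define the following affine functions of the matrix $\xi=\nabla\phi$:
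$$\alpha_i=e_i+\nabla\phi_i\quad(i=1,2),\qquad\beta=\mathrm{Id}+\nabla\phi_3,$$
$$y_a=\tfrac12\partial_a\phi_4^{aa},\qquad E^{ab}_c=\partial_c\phi_4^{ab}-\delta_{ac}y_b-\delta_{bc}y_a.$$
Repeated indices are not summed. Put $|\alpha|=|\alpha_1|+|\alpha_2|$.

Let $\mathcal C_i$ be the convex cone $\{v:|v-v_ie_i|\le v_i/50\}$. The Lipschitz function
$$\operatorname{sgn}(x_i)\min\big\{|x_i|,\,2(|x_i|-\ell_i(x))_+\big\},\qquad\ell_i(x)=\Big(300-\frac{|x-x_ie_i|}{50}\Big)_+,$$
has gradient in $\mathcal C_i$, vanishes on $B_{200}$, and equals $x_i$ outside a bounded set. Mollifying with an even kernel gives smooth functions $W_1,W_2$ and a radius $R_0>100$ with
$$\nabla W_i\in\mathcal C_i,\qquad W_i=0\text{ on }B_{100},\qquad W_i=x_i\text{ outside }B_{R_0}.$$

Let $Z(x)=\rho(|x|)x$, where $\rho$ is smooth and nondecreasing, equals $0$ on $[0,R_0]$, and equals $1$ on $[2R_0,\infty)$. Then $\det\nabla Z\ge0$. Put $R=3R_0$, and let $U\in C_c^\infty(B_R;\mathbb R^{n\times n})$ equal $x\otimes x$ on $B_{2R_0}$. Define
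$$V=(W_1-x_1,\ W_2-x_2,\ Z-x,\ U).$$

Choose $\tau>0$ so that $|\xi|\le\tau$ implies $\alpha_i\in\mathcal C_i$, $|\alpha_i|\ge\frac34$ and $\det\beta\ge\frac12$. Set
$$K=\nabla V(\mathbb R^n)\cup\{|\xi|\le\tau\},\qquad\varrho(\xi)=\operatorname{dist}(\xi,K).$$
On the compact set $K$ we have $\alpha_i\in\mathcal C_i$ and $\det\beta\ge0$. Each point of $K$ is of one of two types.

- **Inner.** It equals $\nabla V(x)$ with $|x|\le2R_0$. Then $y=x$ and $E=0$. Moreover, $\alpha=0$ if $|x|\le100$, $\beta=0$ if $|x|\le R_0$, and $\alpha_i=e_i$ if $|x|\ge R_0$.
- **Outer.** It satisfies $|\alpha_1|,|\alpha_2|\ge\frac34$ and $\det\beta\ge\frac12$.

We use Lipschitz truncation [AF, Z] in the following standard form. Given a compactly supported Lipschitz $\phi$ and $L>0$, there is a compactly supported Lipschitz $\widetilde\phi$ with
$$|\nabla\widetilde\phi|\le CL,\qquad\|\nabla\phi-\nabla\widetilde\phi\|_1\le C\int_{|\nabla\phi|>L}|\nabla\phi|.$$
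It is obtained by Lipschitz extension of $\phi$ from $\{M|\nabla\phi|\le2L\}$. Taking $L=2\max_K|\xi|$ gives a constant $\Lambda=\Lambda(n)$ with
$$|\nabla\widetilde\phi|\le\Lambda,\qquad\|\nabla\phi-\nabla\widetilde\phi\|_1\le C\int\varrho(\nabla\phi).\tag{3.1}$$

For $|\xi|\le\Lambda$ and $i=1,2$, we have
$$\alpha_i\cdot v\ge\tfrac1{50}|\alpha_i|-C\varrho\qquad\text{if }\tfrac1{20}\le v_i\le2,\quad|v-v_ie_i|\le\tfrac65,\tag{3.2}$$
$$|\beta|\le C|\alpha_i|+C\varrho,\tag{3.3}$$
$$|\det\beta|\le\det\beta+C\varrho,\qquad|E|\le C|\det\beta|+C\varrho,\tag{3.4}$$
$$|\alpha|\le C(|y|-50)_+^s+C|\det\beta|+C\varrho.\tag{3.5}$$
Indeed, the description of $K$ shows that each inequality holds on $K$, where $\varrho=0$. All expressions are locally Lipschitz in $\xi$, so comparison with a nearest point of $K$ gives the general case.

### 3.2. Local rigidity

In the next two lemmas, all functions of $\xi$ are evaluated at $\nabla\phi(x)$.

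**Lemma 3.2.** *Suppose $|\nabla\phi|\le\Lambda$ on $B_2$. Put $\mu=\langle|\alpha|\rangle_{B_1}$ and $\Delta=\langle\varrho\rangle_{B_2}$. There is a map $P(x)=\lambda x+P_0$, with $\lambda\in\mathbb R$ and $P_0\in\mathbb R^n$, such that*
$$\int_{B_1}\big(|\det\beta|+|y-P|^s\big)\le C\big(\mu^{1+1/(2n)}+\Delta\big).$$

*Proof. Step 1: propagation to a larger ball.* Let $|z|\le6/5$. For some $i\in\{1,2\}$ we have $|z_i|\le17/20$. Consider the triangle with successive vertices $-\frac9{10}e_i$, $z$, $\frac9{10}e_i$, translated by $w\in B_{1/10}$. It lies in $B_2$. Its first two edge vectors satisfy the conditions in (3.2), and its third edge lies in $B_1$.

Since $\alpha_i$ is a gradient, its circulation around the triangle vanishes for almost every $w$. Apply (3.2) on the first two edges and integrate in $w$. With $v=z+\frac9{10}e_i$, this gives
$$\int_0^1\int_{B(z-tv,1/10)}|\alpha_i|\,dx\,dt\le C(\mu+\Delta).$$
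For $t\le1/50$, the ball of integration contains $B(z,1/20)$. By (3.3) and a finite covering,
$$\int_{B_{6/5}}|\beta|\le C(\mu+\Delta).$$

*Step 2: a superlinear gain.* We have $\beta=\nabla u$ for $u=x+\phi_3$. Take a cutoff $0\le\vartheta\in C_c^\infty(B_{6/5})$ equal to $1$ on $B_1$. Integrate by parts using the divergence form of the determinant, then use Morrey's inequality and the boundedness of $\beta$. With all norms taken on $B_{6/5}$,
$$\Big|\int\vartheta\det\beta\Big|\le C\|u-u(0)\|_\infty\int_{B_{6/5}}|\beta|^{n-1}\le C\|\beta\|_{2n}\|\beta\|_1\le C\|\beta\|_1^{1+1/(2n)}.$$
Since $\Delta$ and $E$ are bounded, (3.4) and Step 1 give
$$\int_{B_1}\big(|\det\beta|+|E|^s\big)\le C\big(\mu^{1+1/(2n)}+\Delta\big).\tag{3.6}$$

*Step 3: identifying $y$.* For $a\ne b$, equality of the mixed derivatives of $\phi_4$ gives, in distributions,
$$2\partial_by_a=\partial_aE^{aa}_b,\qquad\partial_by_b-\partial_ay_a=\partial_aE^{ab}_b-\partial_bE^{ab}_a.$$
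Put $\theta=\partial_1y_1$. The entries of $\nabla y-\theta\,\mathrm{Id}$ are then linear combinations of first derivatives of $E$. Given $b$, choose $a\ne b$. The identity $\partial_b\partial_ay_a=\partial_a\partial_by_a$ shows that $\partial_b\theta$ is a linear combination of second derivatives of $E$.

We use Nečas's inequality on the ball,
$$\inf_{c\in\mathbb R}\|v-c\|_{W^{-l,s}(B_1)}\le C\|\nabla v\|_{W^{-l-1,s}(B_1)},\qquad l=0,1.$$
It is dual to the boundedness of Bogovskiĭ's right inverse of the divergence, from mean-zero functions in $W_0^{l,s'}$ to $W_0^{l+1,s'}$; see [G, §III.3].

The case $l=1$ gives a constant $\lambda$ with $\|\theta-\lambda\|_{W^{-1,s}}\le C\|E\|_s$. Hence $\|\nabla(y-\lambda x)\|_{W^{-1,s}}\le C\|E\|_s$. The case $l=0$ now gives $P_0$ with $\|y-\lambda x-P_0\|_s\le C\|E\|_s$. Together with (3.6), this proves the lemma. ∎

For $\psi$ as in Proposition 3.1, define
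$$h(\xi)=\psi(y)\,(1-2|\alpha_1|)_+.$$
Then $|h|\le1$, $\operatorname{Lip}h\le C$, and $h=0$ for $|\xi|\le\tau$. The description of $K$ gives $h(\nabla V)=\psi$ on $\mathbb R^n$.

**Lemma 3.3.** *Let $\phi$ be compactly supported with $|\nabla\phi|\le\Lambda$, and let $S=\{x:|\alpha_1|<\frac12\}$. Then*
$$\Big|\int h\,dx\Big|\le C\int_S(M\varrho)^{1/s}\,dx.$$

*Proof.* We choose first $\mu_0\in(0,1)$ and then $\varepsilon_0>0$ sufficiently small, depending only on $n$ and $s$. Let $H$ be the set of Lebesgue points of $\nabla\phi$ at which $h\ne0$ and $M\varrho\le\varepsilon_0$.

*Step 1: a stopping radius.* At $x\in H$ we have $|y|<1$, $|\alpha_1|<\frac12$ and $\varrho\le\varepsilon_0$. A nearest point of $K$ is therefore inner with $|y|<2$, so it has $\alpha=0$. Thus $|\alpha(x)|\le C\varepsilon_0<\mu_0$.

Let $r>0$ be the first radius at which
$$\langle|\alpha|\rangle_{B(x,r)}=\mu_0\qquad\text{or}\qquad\langle|y|\rangle_{B(x,r)}=19.$$
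Since $|\alpha|=2$ outside $\operatorname{supp}\phi$, this radius exists and is bounded independently of $x$. Translate and rescale so that $B(x,r)=B_1$. Then $\mu\le\mu_0$, $\Delta\le\varepsilon_0$ and $\langle|y|\rangle_{B_1}\le19$.

Lemma 3.2 gives $\langle|y-P|\rangle_{B_1}\le1$, and so $\langle|P|\rangle_{B_1}\le20$. The even and odd parts of $P$ satisfy the same bound. Since $\langle|x|\rangle_{B_1}\ge2/3$, we get $|P_0|\le20$ and $|\lambda|\le30$. In particular, $|P|\le50$ on $B_1$.

Now (3.5) and Lemma 3.2 imply $\mu\le C(\mu^{1+1/(2n)}+\Delta)$. For small $\mu_0$ we can absorb the first term, and for small $\varepsilon_0$ we obtain
$$\mu\le C\Delta<\mu_0.\tag{3.7}$$
So the second stopping condition is the one that holds. Hence $\langle|P|\rangle_{B_1}\ge18$, and
$$|P_0|+|\lambda|\ge18.$$
Also, $|h-\psi\circ P|\le|y-P|+2|\alpha_1|$. Lemma 3.2 and (3.7) therefore give
$$\int_{B_1}|h-\psi\circ P|\le C\Delta^{1/s}.\tag{3.8}$$

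*Step 2: a ball on which cancellation occurs.* We find a ball $D\ni0$ of radius at least $1/150$ such that
$$5D\subset B_1,\qquad\int_D\psi\circ P=0,\qquad\psi\circ P=0\text{ on }5D\setminus D.$$

- If $|P_0|<2$, then $16\le|\lambda|\le30$. Take $D=\{|P|<2\}$, whose radius lies in $[1/15,1/8]$, and use $\int\psi=0$.
- If $|P_0|\ge2$, take $D=B_{1/150}$. Then $|P|\ge1$ on $5D$.

By (3.7), $|B_1\setminus S|\le C\varepsilon_0$, so $|D\cap S|\ge|D|/2$ for small $\varepsilon_0$. Moreover, $\Delta\le M\varrho$ on $D$. Returning to the original variables and using (3.8), we have a ball $D_x\ni x$ with
$$\Big|\int_{D_x}h\Big|+\int_{5D_x\setminus D_x}|h|\le C\int_{D_x\cap S}(M\varrho)^{1/s}.\tag{3.9}$$

*Step 3: covering.* Vitali's covering lemma gives disjoint balls $D_\nu$ from this family with $H\subset\bigcup_\nu5D_\nu$. Since $h=0$ outside $S$,
$$\Big|\int h\Big|\le\sum_\nu\Big(\Big|\int_{D_\nu}h\Big|+\int_{5D_\nu\setminus D_\nu}|h|\Big)+\big|S\cap\{M\varrho>\varepsilon_0\}\big|.$$
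Apply (3.9) to the sum and Chebyshev's inequality to the last term. ∎

### 3.3. Proof of Proposition 3.1

For $\phi$ as in Lemma 3.3, the weak $(1,1)$ maximal inequality gives
$$\int_S(M\varrho)^{1/s}\le\eta|S|+\int_\eta^\infty|\{M\varrho>t^s\}|\,dt\le\eta|S|+C\eta^{1-s}\int\varrho(\nabla\phi).$$
The function $(3-4|\alpha_1|)_+$ is at least $1$ on $S$ and vanishes for $|\xi|\le\tau$. So, for a suitable $C_1$,
$$g_0=h+C_1\eta\,(3-4|\alpha_1|)_++C_1\eta^{1-s}\varrho$$
satisfies $\int g_0(\nabla\phi)\ge0$ whenever $\phi$ is compactly supported and $|\nabla\phi|\le\Lambda$.

Since $\operatorname{Lip}g_0\le C\eta^{1-s}$, the truncation (3.1) gives
$$\int g_0(\nabla\phi)\ge-C_2\eta^{1-s}\int\varrho(\nabla\phi)$$
for every compactly supported Lipschitz $\phi$. Thus $g=g_0+C_2\eta^{1-s}\varrho$ satisfies (a) and (b). Property (c) follows from $h(\nabla V)=\psi$, $\varrho(\nabla V)=0$ and the compact support of $V$. ∎

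## 4. Proof of Theorem B

We construct a signed integrand $F$ whose integral is nonnegative on compactly supported maps. A chain of shrinking copies of $V$ creates negative energy and concentrates the compensating positive energy in a tiny ball. A chain of translated copies then moves that positive energy out of the domain.

### 4.1. Parameters and the integrand

Increasing $p$ slightly if necessary, we may assume $p>1$. Fix $\sigma$ and $\gamma$ with
$$\frac nq<\sigma<\frac{n-1}p,\qquad0<\gamma<\min\{1,\ \sigma/3,\ q\sigma-n\}.$$
This is where $q>np/(n-1)$ is used. Note that $\sigma<n-1$.

Put $\varepsilon=\gamma/(2n+2)$. Choose an integer $N>4R$ so large that $\kappa=(1+\varepsilon)^N$ satisfies
$$\kappa\ge3,\qquad(n+1)/\kappa<n-1-\sigma.\tag{4.1}$$
All congruences below are modulo $N$. Let $r_0>0$ be small, with $r_0^\varepsilon\le\frac12$, and define $r_{j+1}=r_j^{1+\varepsilon}$. Then $r_{j+1}\le r_j/2$ and $r_{j+N}=r_j^\kappa$. The constants $C$ below do not depend on $r_0$ or on the scale indices.

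Fix $0\le\chi\in C_c^\infty(B_{1/2})$ with integral one, and write $\chi_r=r^{-n}\chi(\cdot/r)$. Fix $e\in\mathbb R^n$ with $|e|=\frac12$ and $\mathbb Re\cap\mathbb Z^n=\{0\}$. The functions
$$\psi_j=\chi_{r_j^\varepsilon}-\chi,\qquad\psi^*=\chi(\cdot-e)-\chi$$
are supported in $B_1$, have mean zero, and have Lipschitz constants at most $Cr_j^{-\gamma/2}$.

Divide them by this bound, apply Proposition 3.1 with $s=1+\gamma/6$ and $\eta=r_j^3$, and multiply back. We obtain functions $g_j,g_j^*$ that satisfy (b) and vanish for $|\xi|\le\tau$. Their Lipschitz constants are at most $Cr_j^{-\gamma}$, and their errors in (c) are at most $Cr_j^2$. Define
$$G_j(\xi)=r_j^{-n}g_j(r_j^\sigma\xi),\qquad G_j^*(\xi)=r_j^{-n}g_j^*(r_j^\sigma\xi),\qquad v_j(x)=r_j^{1-\sigma}V(x/r_j).$$

Both $G_j$ and $G_j^*$ vanish for $|\xi|\le\tau r_j^{-\sigma}$. Their Lipschitz constants are at most $CL_j$, where $L_j=r_j^{\sigma-n-\gamma}$. Consequently
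$$|G_j(\xi)|+|G_j^*(\xi)|\le Cr_j^{q\sigma-n-\gamma}|\xi|^q.\tag{4.2}$$
The map $v_j$ is supported in $B_{Rr_j}$ and satisfies $|\nabla v_j|\le Cr_j^{-\sigma}$. By scaling,
$$\big\|G_j(\nabla v_j)-(\chi_{r_{j+1}}-\chi_{r_j})\big\|_1\le Cr_j^2,\tag{4.3}$$
$$\big\|G_j^*(\nabla v_j)-(\chi_{r_j}(\cdot-r_je)-\chi_{r_j})\big\|_1\le Cr_j^2.\tag{4.4}$$
For small $r_0$ we also have
$$\sum_{i\le j-N}|\nabla v_i|\le Cr_j^{-\sigma/\kappa}\le\tau r_j^{-\sigma}.\tag{4.5}$$

Take $m=2Nm_0$. Split $\xi\in\mathbb R^{m\times n}$ into blocks $\xi_l,\xi_l^*\in\mathbb R^{m_0\times n}$, $0\le l<N$, and define
$$F_l=\sum_{j\equiv l}G_j,\qquad F^*=\sum_{j\equiv0}G_j^*,\qquad F(\xi)=\sum_{l=0}^{N-1}\big(F_l(\xi_l)+F^*(\xi_l^*)\big).$$
The sums are locally finite, so $F$ is continuous. By (4.2) and (b),
$$|F(\xi)|\le C|\xi|^q,\qquad\int F(\nabla\phi)\ge0\quad\text{for all compactly supported Lipschitz }\phi.\tag{4.6}$$

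Put $c_0=\max\chi_{r_0}$ and define
$$f_0(\xi)=\inf_{\phi\in W_0^{1,\infty}(Q;\mathbb R^m)}\int_Q\big(c_0+F(\xi+\nabla\phi)\big)_+\,dx.$$
By Dacorogna's formula [D, Theorem 6.9], $f_0$ is the quasiconvex envelope of $(c_0+F)_+$, and in particular it is quasiconvex. From the definition and (4.6),
$$0\le f_0\le(c_0+F)_+\le c_0+C|\xi|^q,\qquad f_0(0)=c_0.\tag{4.7}$$

### 4.2. Concentrating the positive energy

Let $J$ be a large multiple of $N$, and set
$$w_l=\sum_{j<J,\ j\equiv l}v_j.$$
For small $r_0$ these maps are supported in $B_{1/2}$. They are bounded in $W^{1,p}$ uniformly in $J$, because $\sigma<n/p$.

Let $j\equiv l$. If $j\ge J$, then $G_j(\nabla w_l)=0$ by (4.5). If $j<J$, write $w_l=w^-+v_j+w^+$, where $w^-$ contains the smaller indices and $w^+$ the larger ones. Then
$$\|\nabla w^+\|_1\le Cr_j^{\kappa(n-\sigma)}.$$
By (4.5), the difference $G_j(\nabla w^-+\nabla v_j)-G_j(\nabla v_j)$ vanishes outside $B_{Rr_j}$ and is bounded by $CL_jr_j^{-\sigma/\kappa}$ inside. Therefore
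$$\begin{aligned}
\|G_j(\nabla w_l)-G_j(\nabla v_j)\|_1&\le CL_j\big(r_j^{\kappa(n-\sigma)}+r_j^{n-\sigma/\kappa}\big)\\
&=C\big(r_j^{(\kappa-1)(n-\sigma)-\gamma}+r_j^{\sigma(1-1/\kappa)-\gamma}\big)\le Cr_j^\gamma.
\end{aligned}$$
Sum over $j$ and telescope using (4.3). We now fix $r_0$ so small that, for every $J$,
$$\Big\|\sum_lF_l(\nabla w_l)-(\chi_{r_J}-\chi_{r_0})\Big\|_1\le Cr_0^\gamma\le\frac14.\tag{4.8}$$

### 4.3. Moving it out of the domain

We first estimate $F^*(\nabla v_J)$. The terms with $j>J$ vanish by (4.5). By (4.1), the terms with $j<J$ have total $L^1$ norm at most
$$CL_{J-N}\,r_J^{n-\sigma}\le Cr_J^{\,n-\sigma-(n+1)/\kappa}=o(r_J).$$
Together with (4.4), this gives
$$\big\|F^*(\nabla v_J)-(\chi_{r_J}(\cdot-r_Je)-\chi_{r_J})\big\|_1=o(r_J)\qquad(J\to\infty).\tag{4.9}$$

Fix a positive integer $\ell$. Let $Q_\ell=(0,\ell)^n$, and let $\mathcal Z$ be the set of centres of its $\ell^n$ unit cubes. Put $i_*=\lceil4n\ell/r_J\rceil$ and
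$$t_l=\sum_{z\in\mathcal Z}\ \sum_{0\le i<i_*,\ i\equiv l}v_J(\cdot-z-ir_Je).$$

For large $J$, the summands of each $t_l$ have disjoint supports. For the same $z$ this follows from $N>4R$. For different $z$ it holds because the parallel lines $z+\mathbb Re$ are distinct.

There are at most $C\ell^{n+1}/r_J$ summands. Thus, for fixed $\ell$ and $J\to\infty$,
$$\|t_l\|_{W^{1,p}}^p\le C\ell^{n+1}r_J^{\,n-1-\sigma p}\to0.\tag{4.10}$$
Now sum the translates of (4.9). The main terms telescope along each line, and the final term $\chi_{r_J}(\cdot-z-i_*r_Je)$ is supported outside $Q_\ell$. Hence
$$\Big\|\sum_lF^*(\nabla t_l)+\sum_{z\in\mathcal Z}\chi_{r_J}(\cdot-z)\Big\|_{L^1(Q_\ell)}\to0.\tag{4.11}$$
Choose $J=J(\ell)$ so that the left sides of (4.10) and (4.11) are at most $\frac14$.

### 4.4. Conclusion

Let $U_\ell$ be the smooth map with unstarred blocks $\sum_{z\in\mathcal Z}w_l(\cdot-z)$ and starred blocks $t_l$. Then $\|U_\ell\|_{W^{1,p}(Q_\ell)}^p\le C\ell^n$. By (4.8) and (4.11), on $Q_\ell$ we have
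$$F(\nabla U_\ell)=-\sum_{z\in\mathcal Z}\chi_{r_0}(\cdot-z)+\mathcal E_\ell,\qquad\|\mathcal E_\ell\|_{L^1(Q_\ell)}\le\tfrac12\ell^n.$$
Since $c_0-\sum_z\chi_{r_0}(\cdot-z)\ge0$, inequality (4.7) yields
$$\int_{Q_\ell}f_0(\nabla U_\ell)\le c_0\ell^n-\ell^n+\tfrac12\ell^n.$$

Set $u_\ell(x)=\ell^{-1}U_\ell(\ell x)$ for $x\in Q$. Then $\|\nabla u_\ell\|_p\le C$ and $\|u_\ell\|_p\le C/\ell$. Since $p>1$, it follows that $u_\ell\rightharpoonup0$ in $W^{1,p}(Q)$. On the other hand,
$$\int_Qf_0(\nabla u_\ell)\le f_0(0)-\tfrac12\qquad\text{for every }\ell.$$
For sufficiently small $c>0$, the integrand $f=f_0+c(1+|\xi|^p)$ has all the properties stated in Theorem B. ∎
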